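\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\C{{\mathrm C}}
\def\fM{{\mathfrak M}}
\def\cR{{\mathcal R}}
\def\supp{\mathrm{supp}}
\def\rst{\mathrm{rst}}

\begin{document}

\title{The first-order theory of finitely generated\\ locally moving groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\def\thefootnote{}\footnotetext{2020 AMS Classification: 03C60, 20A15, 20E08, 20F10, 37B05.}}

\begin{abstract}
Let $G$ be a finitely generated, topologically transitive group of homeomorphisms of a Hausdorff space. We prove that if every non-empty open set supports a non-trivial element of $G$, then $G$ is bi-interpretable with arithmetic expanded by the word problem of $G$. From this we determine when the theory of $G$, or a single sentence, characterizes $G$ among finitely generated groups; a single sentence suffices whenever $G$ is recursively presented. These results extend theorems of Lasserre and of Koberda and de la Nuez Gonz\'alez on groups acting on manifolds, and they apply to all finitely generated weakly branch groups.
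\end{abstract}

\section{Introduction}

A group $G$ of homeomorphisms of a non-empty Hausdorff space $X$ is {\em locally moving} (or {\em micro-supported}) if for every non-empty open set $U$ some non-trivial element of $G$ fixes all points outside $U$. It is {\em topologically transitive} if for all non-empty open sets $U,V$ there is $g\in G$ with $Ug\cap V\neq\emptyset$. Weakly branch groups, Thompson's groups and topological full groups of minimal Cantor systems have both properties.

A finitely generated group $G$ is {\em first-order rigid} \cite{ALM} if every finitely generated group elementarily equivalent to $G$ is isomorphic to $G$. It is {\em quasi-finitely axiomatizable}, or QFA \cite{Ni}, if it is the only finitely generated group satisfying some sentence, and it is {\em prime} if it embeds elementarily in every model of its theory. Two basic problems for any class of finitely generated groups, going back to Malcev and Tarski, are to describe the definable sets and to decide which of the groups are determined by their theories; see \cite{KMS,KMO}. We solve both for topologically transitive locally moving groups.

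In 2014, Lasserre \cite{La} answered a question of Alt{\i}nel and Muranov \cite{AM} with the following theorem.

\begin{thm}\label{lasserre}
Thompson's groups $F$ and $T$ are bi-interpretable with the ring $\Z$. They are QFA and prime.
\end{thm}

Koberda and de la Nuez Gonz\'alez \cite{KN} have obtained the same conclusions for a class of finitely generated groups of homeomorphisms of compact connected manifolds. Besides a definability condition on the presentation, they require the group to be locally dense in the full homeomorphism group, and in dimension one they need a further hypothesis. Their method counts connected components of supports, and so it is not available on a Cantor set. For branch and weakly branch groups, Wilson \cite{W} and Fari\~na-Asategui \cite{FA} interpreted the structure graph in the group, but this leaves open whether the theory determines the group. Rubin announced that locally moving groups have undecidable theories (see \cite[Section 1]{KN}).

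Our main results, Theorems \ref{A} and \ref{B} below, show that nothing need be assumed about the space or about the local structure of the action.

\begin{cor}\label{recursive}
Let $G$ be a finitely generated, topologically transitive, locally moving group. If $G$ is recursively presented, or more generally has arithmetical word problem, then $G$ is bi-interpretable with the ring $\Z$, and it is QFA and prime.
\end{cor}

A restriction on the word problem is unavoidable, since there are only countably many QFA groups. Rigidity, on the other hand, can hold throughout an uncountable family.

\begin{cor}\label{branch}
Every finitely generated weakly branch group with soluble word problem is QFA. All of the $2^{\aleph_0}$ periodic Grigorchuk groups $G_\omega$ are prime and first-order rigid.
\end{cor}

For each $d$ we fix an effective list $w_0,w_1,\dots$, without repetitions, of all words in $x_1^{\pm1},\dots,x_d^{\pm1}$. The {\em word problem} of a group $G$ with respect to a generating tuple $\bar s=(s_1,\dots,s_d)$ is the set
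$$W(G,\bar s)=\{n\in\N\mid w_n(\bar s)=1\}.$$

\begin{theorem}\label{A}
Let $G$ be a topologically transitive locally moving group generated by a finite tuple $\bar s$, and let $W=W(G,\bar s)$. Then $(G,\bar s)$ is bi-interpretable with $(\N,+,\times,W)$. A relation $R\subseteq G^k$ is definable with parameters in the group $G$ if and only if
$$\{(n_1,\dots,n_k)\mid (w_{n_1}(\bar s),\dots,w_{n_k}(\bar s))\in R\}$$
is definable in $(\N,+,\times,W)$. In particular, all finitely generated subgroups of $G$ are definable.
\end{theorem}

Transitivity cannot be dropped. If $G$ is as in the theorem, then $G\times G$ is locally moving on two copies of $X$. By the Feferman--Vaught theorem its definable subsets are finite unions of sets $A\times B$, so the diagonal subgroup is not definable. Nor can finite generation be weakened to countability: a countable example that does not interpret $(\N,+,\times)$ is given in \cite{KN}.

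\begin{theorem}\label{B}
Let $G$ be a topologically transitive locally moving group generated by a $d$-tuple $\bar s$.
\begin{enumerate}
\item[\rm(a)] A finitely generated group is elementarily equivalent to $G$ if and only if it can be generated by $d$ elements and has the same arithmetical properties as $G$.
\item[\rm(b)] If $G$ is prime then $G$ is first-order rigid. Otherwise there are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated groups elementarily equivalent to $G$.
\item[\rm(c)] $G$ is QFA if and only if $W(G,\bar s)$ is an arithmetical singleton.
\end{enumerate}
\end{theorem}

Arithmetical properties and singletons are defined in Section 2. The groups compared with $G$ in Theorem \ref{B} are abstract groups, with no action given. An example in Section 8 shows that both cases of (b) occur among branch groups.

Corollary \ref{recursive} follows directly. If $W$ is arithmetical then it can be omitted from the structure $(\N,+,\times,W)$, and $\N$ is bi-interpretable with $\Z$. Arithmetical sets are arithmetical singletons, so $G$ is QFA by (c), and hence prime by (b). Part (c) also gives a first-order counterpart of the Boone--Higman theorem.

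\begin{cor}\label{embed}
A finitely generated group embeds in a simple QFA group if and only if its word problem is hyperarithmetical.
\end{cor}

Our starting point is the idea used by Glass and Wilson \cite{GW} for $\ell$-permutation groups, following \cite{W}: rigid stabilizers are centralizers of sets defined by commutator conditions, and so the group can speak of its own action. In the generality that we need, this step is due to Rubin \cite{Ru}. We then adjoin a generic point to the interpreted family of supports. On the orbit of this point, products of conjugates with disjoint supports encode all finite relations; this is the main new step. Finally we remove the generic point by forcing. Forcing was used to obtain interpretations in monadic theories by Gurevich and Shelah \cite{GS}. Two further ideas, both due to Khelif, are acknowledged in Sections 5 and 7.

\section{Preliminaries}

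Groups act on the right, $g^f=f^{-1}gf$ and $[f,g]=f^{-1}g^{-1}fg$. Until the end of Section 7, {\em $G$ is a topologically transitive locally moving group of homeomorphisms of $X$, generated by $\bar s=(s_1,\dots,s_d)$}.

For $g\in G$ and an open set $U$ put
$$\supp(g)=\{\xi\in X\mid \xi g\neq\xi\},\qquad \rst(U)=\{g\in G\mid\supp(g)\subseteq U\}.$$
Supports are open, elements of $\rst(U)$ map $U$ to itself, and elements with disjoint supports commute. We say that $g$ {\em displaces} $U$ if $Ug\cap U=\emptyset$. If the points $\xi g_1,\dots,\xi g_n$ are distinct, then the sets $Vg_1,\dots,Vg_n$ are pairwise disjoint for all small enough neighbourhoods $V$ of $\xi$. We use this without comment.

An open set is {\em regular} if it is the interior of its closure. Passing to the topology that has the regular open sets as a base affects neither our hypotheses nor the family of regular open sets. So we assume that these sets form a base. Write $\sigma(g)$ for the interior of the closure of $\supp(g)$, and let
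$$T=\{\sigma(g)\mid 1\neq g\in G\}.$$
Since $\sigma(g)f=\sigma(g^f)$, the group $G$ acts on $T$. For regular open $U$ we have $g\in\rst(U)$ if and only if $\sigma(g)\subseteq U$. Hence every non-empty open set contains a member of $T$.

The next lemma is well known.

\begin{lemma}\label{long}
Let $U\subseteq X$ be open and non-empty.
\begin{enumerate}
\item[\rm(a)] For each $n$ there are $g\in\rst(U)$ and $\xi\in U$ such that $\xi,\xi g,\dots,\xi g^n$ are distinct.
\item[\rm(b)] $\rst(U)$ is not abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise the orbits of cyclic subgroups of $\rst(U)$ have a largest size $N$, with $2\leq N<\infty$. Suppose that it is attained by the orbit of $\xi$ under $\langle g\rangle$. Choose an open set $V$ with $\xi\in V\subseteq U$ and $V,Vg,\dots,Vg^{N-1}$ pairwise disjoint. By maximality, $g^N$ fixes $V$ pointwise. Take $h\in\rst(V)$ and $\eta\in V$ with $\eta h\neq\eta$. For $1\leq i\leq N$ we have $\eta(hg)^i=\eta hg^i$. This point lies in $Vg^i$ if $i<N$, and equals $\eta h$ if $i=N$. It is never $\eta$, so the orbit of $\eta$ under $\langle hg\rangle$ has more than $N$ points, a contradiction.

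(b) A non-trivial $g\in\rst(U)$ displaces some non-empty open set $V\subseteq U$, and then $g$ commutes with no non-trivial element of $\rst(V)$.
\end{proof}

An {\em arithmetical sentence} is a first-order sentence $\psi$ in the language of $(\N,+,\times)$ with one extra unary predicate. A set $A\subseteq\N$ {\em satisfies} $\psi$ if $(\N,+,\times,A)\models\psi$, and $A$ is an {\em arithmetical singleton} if it is the only set satisfying some $\psi$. Every arithmetical set (that is, every set definable in $(\N,+,\times)$) is an arithmetical singleton, but not conversely.

An isomorphism-invariant property of $d$-generator groups is {\em arithmetical} if there is an arithmetical sentence $\psi$ such that a group $H$ generated by a $d$-tuple $\bar t$ has the property exactly when $W(H,\bar t)$ satisfies $\psi$. Periodicity, simplicity, amenability, residual finiteness, finite presentability and subexponential growth are examples.

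A group $H$ generated by $\bar t$ is interpreted in $(\N,+,\times,W(H,\bar t))$ through the map $n\mapsto w_n(\bar t)$, by formulae depending only on $d$. Moreover an arithmetical sentence expresses that a set is the word problem of some $d$-generator group. This gives the following standard fact.

\begin{lemma}\label{easy}
For each formula $\varphi(x_1,\dots,x_d)$ of group theory there is an arithmetical sentence satisfied by precisely the sets $W(H,\bar t)$ such that $\bar t$ generates $H$ and $H\models\varphi(\bar t)$.
\end{lemma}

A countable structure is prime if and only if the type of each of its tuples is isolated. Thus a finitely generated group is prime as soon as the type of one generating tuple is isolated.

\section{Centralizers}

For $f\in G$ let $D_f$ be the set of elements $g$ satisfying
$$(\forall h)\Big([f,h]\neq1\;\longrightarrow\;(\exists a,b\in\C_G(g))\;\big(1\neq[[h,a],b]\in\C_G(g)\big)\Big),$$
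and let $Y_f=\{g^{12}\mid g\in D_f\}$. The following result takes the place of the description of rigid stabilizers as double centralizers in \cite[Section 4]{GW}. It is due to Rubin \cite{Ru}; we include the proof in the form given by Belk, Elliott and Matucci \cite{BEM}.

\begin{prop}\label{cent}
$\C_G(Y_f)=\rst(\sigma(f))$ for each $f\in G$.
\end{prop}

\begin{proof}
First we show that if $\supp(g)\cap\supp(f)=\emptyset$ then $g\in D_f$. Let $[f,h]\neq1$. Then $h$ displaces a non-empty open set $V\subseteq\supp(f)$. Choose non-commuting $a,b\in\rst(V)$. We have $[h,a]=(a^{-1})^ha$, and $(a^{-1})^h$ commutes with $a$ and $b$ because it is supported in $Vh$. Hence $[[h,a],b]=[a,b]\neq1$. The elements $a$, $b$, $[a,b]$ lie in $\rst(V)$, so they commute with $g$.

Next we show that if $g\in D_f$ then $\supp(g^{12})\cap\supp(f)=\emptyset$. A point of this intersection would be moved by each of $f,g,g^2,g^3,g^4$. It would therefore have an open neighbourhood $V$ displaced by all five elements. Take $1\neq h\in\rst(V)$. Then $[f,h]\neq1$, so there are $a,b\in\C_G(g)$ such that $c=[[h,a],b]$ is non-trivial and commutes with $g$. The set $\supp(c)$ is $g$-invariant and lies in $V\cup Va\cup Vb\cup Vab$. Let $\eta\in\supp(c)$. For some $i,j$ with $0\leq i<j\leq4$ and some $k\in\{1,a,b,ab\}$, both $\eta g^i$ and $\eta g^j$ lie in $Vk$. But then $\eta g^j\in Vk\cap Vkg^{j-i}=(V\cap Vg^{j-i})k=\emptyset$.

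It follows that the elements of $Y_f$ have supports disjoint from $\sigma(f)$, and so $\rst(\sigma(f))\subseteq\C_G(Y_f)$. If $k\notin\rst(\sigma(f))$, then the open set $\supp(k)$ is not contained in the closure of $\supp(f)$. So $k$ displaces a non-empty open set $V$ disjoint from $\supp(f)$. By Lemma \ref{long} there is $g\in\rst(V)$ with $g^{12}\neq1$. Then $g^{12}\in Y_f$ and $[g^{12},k]\neq1$.
\end{proof}

\begin{cor}\label{T}
The set $T$, with inclusion and the action of $G$, is interpretable in $G$ through $g\mapsto\sigma(g)$. The relations `$g\in\rst(\Delta)$', `$\Gamma\cap\Delta=\emptyset$' and `$g$ fixes $\Delta$ pointwise', for $g\in G$ and $\Gamma,\Delta\in T$, are definable. The formulae have no parameters and do not depend on $G$.
\end{cor}

\begin{proof}
Each of $\sigma(g)\subseteq\sigma(f)$ and $g\in\rst(\sigma(f))$ is equivalent to $g\in\C_G(Y_f)$. Two open sets are disjoint if and only if no member of $T$ lies in both. Finally, $g$ fixes $\Delta$ pointwise if and only if $\sigma(g)\cap\Delta=\emptyset$.
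\end{proof}

\section{Generic orbits}

Our hypotheses do not allow us to recover the points of $X$ from $G$. We use filters instead.

A {\em filter} is a non-empty, upward closed subset $P$ of $T$ such that any two members of $P$ contain a common member of $P$. A set $D\subseteq T$ is {\em dense} if each member of $T$ contains a member of $D$; it is {\em dense below} $\Delta$ if this holds for the members of $T$ contained in $\Delta$. A filter is {\em generic} if it meets every dense subset of $T$ that is definable in $G$ with parameters.

There are only countably many such subsets. By choosing a descending chain that meets them in turn, we see that every member of $T$ lies in a generic filter. If $P$ is generic then so is $Pg=\{\Delta g\mid\Delta\in P\}$. Moreover $P$ meets each definable set $D$ that is dense below some $\Delta\in P$, because $D\cup\{\Gamma\mid\Gamma\cap\Delta=\emptyset\}$ is dense and no filter has two disjoint members.

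Write $(G,P)$ for the group $G$ with a unary predicate, also denoted by $P$, for $\{g\mid\sigma(g)\in P\}$. The next lemma is the usual definability of forcing.

\begin{lemma}\label{force}
For each formula $\varphi(\bar x)$ in the language of $(G,P)$ there is a formula $\varphi'(\bar x)$ of group theory, independent of $G$, such that $G\models\varphi'(\bar g)$ if and only if $(G,P)\models\varphi(\bar g)$ for some generic filter $P$.
\end{lemma}

\begin{proof}
We may assume that formulae are built using $\&$, $\neg$ and $\exists$. For $\Delta\in T$ and sentences with parameters from $G$, define $\Vdash$ by induction:
$$\begin{array}{lcl}
\Delta\Vdash u=v&\hbox{if}&u=v\hbox{ in }G;\\
\Delta\Vdash P(u)&\hbox{if}&\Delta\subseteq\sigma(u);\\
\Delta\Vdash\varphi_1\;\&\;\varphi_2&\hbox{if}&\Delta\Vdash\varphi_1\hbox{ and }\Delta\Vdash\varphi_2;\\
\Delta\Vdash(\exists y)\varphi(y)&\hbox{if}&\Delta\Vdash\varphi(g)\hbox{ for some }g\in G;\\
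\Delta\Vdash\neg\varphi&\hbox{if}&\hbox{no }\Gamma\in T\hbox{ with }\Gamma\subseteq\Delta\hbox{ has }\Gamma\Vdash\varphi.
\end{array}$$
For fixed $\varphi$ the relation $\Delta\Vdash\varphi(\bar g)$ is definable by Corollary \ref{T}, and it persists when $\Delta$ is made smaller.

We claim that for generic $P$ we have $(G,P)\models\varphi(\bar g)$ if and only if $\Delta\Vdash\varphi(\bar g)$ for some $\Delta\in P$. This is clear for atomic formulae, and the inductive steps for $\&$ and $\exists$ hold for any filter. For negation, the set of $\Delta$ that force either $\varphi(\bar g)$ or $\neg\varphi(\bar g)$ is definable and dense, so it meets $P$. Also $P$ cannot have a member of each kind, since the two would contain a common member. The claim follows.

As each $\Delta$ lies in a generic filter, we can take $\varphi'(\bar x)$ to be $(\exists\Delta)(\Delta\Vdash\varphi(\bar x))$.
\end{proof}

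Now fix a generic filter $P$ and let
$$\Omega=\{Pg\mid g\in G\}.$$
The sets $[\Delta]=\{\alpha\in\Omega\mid\Delta\in\alpha\}$ with $\Delta\in T$ form a base for a topology on $\Omega$. Since $[\Delta]g=[\Delta g]$, the group $G$ acts transitively on $\Omega$ by homeomorphisms. Write $S(g)$ for the set of points of $\Omega$ moved by $g$.

\begin{prop}\label{orbit}
\begin{enumerate}
\item[\rm(a)] $\Omega$ is Hausdorff, and an element of $G$ that fixes a point of $\Omega$ fixes a neighbourhood of it pointwise.
\item[\rm(b)] For each $\alpha\in\Omega$, each neighbourhood $U$ of $\alpha$ and each $n$, there is $g\in G$ such that $S(g)\subseteq U$ and $\alpha,\alpha g,\dots,\alpha g^n$ are distinct. In particular, $\Omega$ is infinite.
\item[\rm(c)] $G$ acts faithfully on $\Omega$.
\item[\rm(d)] $\Omega$ and the action of $G$ on it are interpretable in $(G,P)$, by formulae independent of $G$ and $P$.
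\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha\in\Omega$ and $g\in G$. The members of $T$ that $g$ either fixes pointwise or displaces form a definable dense set, so $\alpha$ contains one of them, say $\Delta$. If $g$ fixes $\Delta$ pointwise, then it fixes every filter containing $\Delta$, since such a filter is determined by its members that lie in $\Delta$. If $g$ displaces $\Delta$, then $[\Delta]$ and $[\Delta g]$ are disjoint neighbourhoods of $\alpha$ and $\alpha g$. This proves (a).

It also shows that the stabilizer of $P$ consists of the elements that fix some member of $P$ pointwise. This subgroup is definable in $(G,P)$, and $\Omega$ can be identified with its set of right cosets. So (d) holds.

(b) We may assume that $U=[\Delta]$. Consider the set of $\Gamma\in T$ such that $\Gamma,\Gamma g,\dots,\Gamma g^n$ are pairwise disjoint for some $g\in\rst(\Delta)$. It is definable, and it is dense below $\Delta$ by Lemma \ref{long}. So $\alpha$ contains such a set $\Gamma$, and for the corresponding $g$ the points $\alpha,\dots,\alpha g^n$ are distinct. If $\beta\in S(g)$ then $g$ displaces some member of $\beta$. This member lies in $\supp(g)\subseteq\Delta$, and so $\beta\in[\Delta]$.

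(c) Let $g\neq1$, so that $g$ displaces a non-empty open subset of $X$. By topological transitivity, the definable set of those $\Gamma$ such that $g$ displaces $\Gamma f$ for some $f\in G$ is dense. If $\Gamma\in P$ lies in this set, then $g$ moves the corresponding point $Pf$.
\end{proof}

\section{Finite relations}

Let $\fM$ be the two-sorted structure consisting of the group $G$, the set $\Omega$, the action, and constants for $\bar s$. A family of relations on $\Omega$ is {\em definable} if its members are the relations defined in $\fM$ by one formula as the parameters range over a definable set. We can quantify over the members of such a family. All formulae in this section and the next depend only on $d$ (and on the arity $k$, where one occurs), and not on $G$, $\bar s$ or $P$.

Put $\Sigma=\{s_1^{\pm1},\dots,s_d^{\pm1}\}$, and call $\alpha$ and $\alpha s$ {\em adjacent} for $\alpha\in\Omega$ and $s\in\Sigma$. This makes $\Omega$ an infinite, connected, locally finite graph. The idea of recognizing finite sets through connectedness and shortest paths in such a graph comes from Khelif's work on groups acting on atomic Boolean algebras \cite{LB}. There the finite sets, and the means of comparing their sizes, are supplied by the hypotheses. Here both have to be constructed.

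\begin{lemma}\label{sets}
Some definable family of subsets of $\Omega$ contains all finite subsets.
\end{lemma}

\begin{proof}
For $x\in G$, call a subset $A$ of $\Omega$ {\em $x$-closed} if every point of $S(x)$ that is adjacent to a point of $A$ lies in $A$. For $\alpha\in\Omega$ let
$$K(x,\alpha)=\bigcap\{S(y)\mid y\in G,\ \alpha\in S(y),\ S(y)\hbox{ is $x$-closed}\}.$$
These sets form a definable family. We claim that it contains every non-empty finite connected set $F$.

Write $F=\{\alpha g_1,\dots,\alpha g_n\}$, with the points distinct and $g_1=1$. By Proposition \ref{orbit}(a) there is an open neighbourhood $U$ of $\alpha$ such that the sets $Ug_i$ are pairwise disjoint and, for all $i,j$ and all $s\in\Sigma$,
$$\hbox{either $g_is$ and $g_j$ agree on $U$,}\quad\hbox{or}\quad Ug_is\cap Ug_j=\emptyset.\eqno(*)$$
For $u\in G$ with $S(u)\subseteq U$ put $\hat u=u^{g_1}\cdots u^{g_n}$. The factors move disjoint sets, so
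$$S(\hat u)=S(u)g_1\cup\dots\cup S(u)g_n.$$
By Proposition \ref{orbit}(b) we can choose $u$ with $\alpha\in S(u)\subseteq U$. Let $x=\hat u$. Since $F$ is connected and $F\subseteq S(x)$, every $x$-closed set containing $\alpha$ contains $F$. Hence $F\subseteq K(x,\alpha)$.

Now let $\beta\notin F$. Choose $v\in G$ with
$$\alpha\in S(v)\subseteq U\setminus\{\beta g_1^{-1},\dots,\beta g_n^{-1}\}.$$
Then $S(\hat v)$ contains $\alpha$ but not $\beta$. Suppose that $\gamma\in S(v)$, $s\in\Sigma$ and $\gamma g_is\in S(x)$. Then $\gamma g_is\in Ug_j$ for some $j$, and $(*)$ gives $\gamma g_is=\gamma g_j\in S(\hat v)$. So $S(\hat v)$ is $x$-closed and $\beta\notin K(x,\alpha)$. The claim is proved.

An arbitrary finite set $F_0$ lies in some such $F$. With the notation above, let $z$ be the product of those $u^{g_i}$ for which $\alpha g_i\in F_0$. Then $F_0=K(x,\alpha)\cap S(z)$, and the sets of this form make up a definable family.
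\end{proof}

To encode an equivalence relation, we attach the label $m$ to a point by making one element act there as the $m$th power of another.

\begin{lemma}\label{equiv}
Some definable family of binary relations on $\Omega$ contains every equivalence relation on every finite subset of $\Omega$.
\end{lemma}

\begin{proof}
Let $\varepsilon(\beta,\beta',x,y)$ be the formula which says that there are $g,z\in G$ with
$$\beta g=\beta',\qquad \beta yg=\beta'y,\qquad \beta\in S(z),$$
$$(\forall\gamma\in S(z))\;(\gamma x\in S(z)\;\;\&\;\;\gamma xg=\gamma gx).$$
If $g,z$ satisfy the first, third and fourth of these conditions, then induction gives
$$\beta x^rg=\beta'x^r\quad\hbox{for all }r\geq0.\eqno(**)$$

Let $F$ consist of distinct points $\alpha_i=\alpha g_i$ for $1\leq i\leq n$. Given an equivalence relation on $F$, choose $m(1),\dots,m(n)\in\{1,\dots,n\}$ such that $m(i)=m(j)$ exactly when $\alpha_i,\alpha_j$ are equivalent. Choose a neighbourhood $U$ of $\alpha$ with the sets $Ug_i$ pairwise disjoint, and $u\in G$ such that $S(u)\subseteq U$ and $\alpha,\alpha u,\dots,\alpha u^n$ are distinct. Put
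$$u_i=u^{g_i},\qquad x=u_1\cdots u_n,\qquad y=u_1^{m(1)}\cdots u_n^{m(n)}.$$
On $S(u_i)$ the element $x$ acts as $u_i$. So $\alpha_i,\alpha_ix,\dots,\alpha_ix^n$ are distinct, and $\alpha_iy=\alpha_ix^{m(i)}$.

If $\varepsilon(\alpha_i,\alpha_j,x,y)$ holds, with witnesses $g,z$, then by $(**)$
$$\alpha_jx^{m(i)}=\alpha_ix^{m(i)}g=\alpha_iyg=\alpha_jy=\alpha_jx^{m(j)},$$
and so $m(i)=m(j)$. Conversely, let $m(i)=m(j)$, and take $g=g_i^{-1}g_j$ and $z=u_i$. The first and third conditions are clear. The fourth holds because $u_i^g=u_j$ and $S(u_i)g=S(u_j)$. The second then follows from $(**)$ with $r=m(i)$.

Thus the given relation is the restriction to $F$ of the relation defined by $\varepsilon$ with parameters $x,y$. The result follows from Lemma \ref{sets}.
\end{proof}

\begin{lemma}\label{rels}
For each $k\geq1$, some definable family $\cR_k$ of $k$-ary relations on $\Omega$ contains all finite ones.
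\end{lemma}

\begin{proof}
Let $R\subseteq\Omega^k$ be finite, and let $A$ be the set of all coordinates of its members. As $\Omega$ is infinite, we can choose distinct points $\gamma_r\notin A$ for $r=(r_1,\dots,r_k)\in R$. Let $B$ be the set of these points. For $1\leq i\leq k$ let $\sim_i$ be the equivalence relation on $A\cup B$ with classes $\{\alpha\}\cup\{\gamma_r\mid r_i=\alpha\}$, where $\alpha\in A$. Then $(\alpha_1,\dots,\alpha_k)\in R$ if and only if all $\alpha_i$ lie in $A$ and there is $\gamma\in B$ with $\alpha_i\sim_i\gamma$ for all $i$. Now apply Lemmas \ref{sets} and \ref{equiv} to $A$, $B$ and the relations $\sim_i$.
\end{proof}

The families $\cR_k$ may also have infinite members, which we now discard.

\begin{prop}\label{finite}
For each $k\geq1$, the family of all finite $k$-ary relations on $\Omega$ is definable.
\end{prop}

\begin{proof}
Let $\alpha\neq\beta$. A {\em route} from $\alpha$ to $\beta$ is a member of $\cR_2$ that is the graph of an injective partial map $\rho$ with the following properties: each point of the domain is adjacent to its image; $\alpha$ is in the domain but not in the range; and each point of the range other than $\beta$ is in the domain. This is a first-order condition.

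Let $m$ be the distance from $\alpha$ to $\beta$. A shortest path gives a route whose domain has $m$ points. For any route $\rho$, the points $\alpha,\alpha\rho,\alpha\rho^2,\dots$ are distinct as long as they are defined, and the sequence either is infinite or ends at $\beta$. So the domain of every route has at least $m$ points.

Distances in $\Omega$ are unbounded. Therefore a set $A\subseteq\Omega$ is finite if and only if there are distinct $\alpha,\beta$ such that, for every route $\rho$ from $\alpha$ to $\beta$, some member of $\cR_2$ is the graph of an injection from $A$ to the domain of $\rho$. Applied to the set of coordinates of a member of $\cR_k$, this gives a first-order condition on the parameters that holds exactly when that member is finite.
\end{proof}

\section{Interpretability of arithmetic}

Define $e\colon\N\to G$ by $e(n)=w_n(\bar s)$.

\begin{lemma}\label{eval}
There is an interpretation of $(\N,+,\times)$ in $\fM$ for which the map $e$ is definable.
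\end{lemma}

\begin{proof}
By Proposition \ref{finite} we may quantify over finite relations on $\Omega$. Represent $n$ by the subsets of $\Omega$ of size $n$. Two finite sets represent the same number if and only if some finite binary relation is a bijection between them. Addition is given by disjoint unions, and $|A|\,|B|=|C|$ if and only if some finite ternary relation is the graph of a bijection $A\times B\to C$.

A finite sequence $\gamma_0,\dots,\gamma_l$ in $\Omega$ can be represented by a set $I\subseteq\Omega$ of size $l+1$, a total order on $I$ and a map $I\to\Omega$. Here $\gamma_i$ is the image of the element of $I$ whose set of predecessors represents $i$. So we may quantify over finite sequences and refer to their $i$th terms.

The length and the $i$th letter of $w_n$ are recursive functions of $n$ and $i$, and hence are definable in $(\N,+,\times)$. Now $\alpha e(n)=\beta$ if and only if there is a sequence $\alpha=\gamma_0,\dots,\gamma_l=\beta$, where $l$ is the length of $w_n$, such that $\gamma_i=\gamma_{i-1}s_j^{\pm1}$ whenever the $i$th letter of $w_n$ is $x_j^{\pm1}$. So this relation between $\alpha$, $n$ and $\beta$ is definable. By Proposition \ref{orbit}(c), we have $g=e(n)$ if and only if $\alpha g=\alpha e(n)$ for all $\alpha\in\Omega$.
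\end{proof}

This copy of $\N$ depends on $P$, so we transfer it to the underlying set of $G$. Let $\nu\colon\N\to G$ be the bijection that lists the elements of $G$ in order of first appearance in $e(0),e(1),\dots$. Define operations $\oplus$, $\otimes$ and $E$ on $G$ by
$$\nu(m)\oplus\nu(n)=\nu(m+n),\qquad\nu(m)\otimes\nu(n)=\nu(mn),\qquad E(\nu(n))=e(n).$$

\begin{prop}\label{ops}
The operations $\oplus$, $\otimes$, $E$ are definable in the group $G$ with parameters $\bar s$, by formulae depending only on $d$.
\end{prop}

\begin{proof}
The set $W=W(G,\bar s)=e^{-1}(1)$ is definable in $\fM$ by Lemma \ref{eval}. The relation $\nu(n)=e(m)$ is decided by a fixed algorithm with oracle $W$, so it is definable in $(\N,+,\times,W)$. Hence $\nu$ and the three operations are definable in $\fM$. By Proposition \ref{orbit}(d) the operations are definable in $(G,P)$ with parameters $\bar s$.

Neither the operations nor the formulae depend on $P$. So if $\varphi$ is one of these formulae, then $\varphi$ defines the same relation in $(G,P)$ for all generic $P$. The formula $\varphi'$ of Lemma \ref{force} therefore defines this relation in $G$.
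\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{ops}, the map $\nu$ identifies $(\N,+,\times,W)$ with the structure $(G,\oplus,\otimes,E^{-1}(1))$, which is definable in $(G,\bar s)$. The map $e$ interprets $(G,\bar s)$ in $(\N,+,\times,W)$. The two composite coordinate maps are $E$, which is definable in $(G,\bar s)$, and $m\mapsto\nu^{-1}(e(m))$, which is recursive in $W$. So we have a bi-interpretation.

If $R\subseteq G^k$ is definable with parameters, then its inverse image under $e$ is definable in $(\N,+,\times,W)$. Conversely, if this inverse image is definable, then its image under $\nu$ is definable in $(G,\bar s)$, and applying $E$ gives $R$. Finally, the inverse image of a finitely generated subgroup is recursively enumerable in $W$.
\end{proof}

\section{Finitely generated models}

We now apply the formulae of Proposition \ref{ops} in an arbitrary finitely generated group. The use of finite generation to exclude non-standard integers is Khelif's idea; see \cite{Kh} and \cite[Theorem 7.15]{Ni}.

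\begin{prop}\label{theta}
There is a formula $\theta(x_1,\dots,x_d)$ with $G\models\theta(\bar s)$ and the following property. If $H$ is a finitely generated group and $H\models\theta(\bar t)$, then $\bar t$ generates $H$, and the formulae for $\oplus$, $\otimes$, $E$ with parameters $\bar t$ define a copy of $(\N,+,\times)$ on $H$ and the map $n\mapsto w_n(\bar t)$.
\end{prop}

\begin{proof}
Let $\lambda(g)$ be the least length of a word $w_n$ with $e(n)=g$. If we identify $\N$ with $(G,\oplus,\otimes)$, then $\lambda$ is definable in $(G,\bar s)$. Let $\theta(\bar t)$ say the following about the relations that our formulae define when $\bar s$ is replaced by $\bar t$:
\begin{enumerate}
\item[(i)] $\oplus$ and $\otimes$ make the underlying set into the non-negative part $M$ of a discretely ordered commutative ring;
\item[(ii)] $\lambda$ maps the group onto $M$, with $\lambda(1)=0$ and $\lambda(gh)\leq\lambda(g)\oplus\lambda(h)$;
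\item[(iii)] $E$ maps $M$ onto the group and sends the index of the empty word to $1$, and $E(n)=E(m)t_j^{\pm1}$ whenever $w_n$ is $w_m$ followed by $x_j^{\pm1}$.
\end{enumerate}
Condition (i) needs only finitely many axioms. The relations between $m$ and $n$ in (iii) are expressed by fixed formulae of arithmetic. Since $G$ is infinite it has elements of every length, and so $G\models\theta(\bar s)$.

Suppose that $H\models\theta(\bar t)$. Take a finite generating set of $H$ closed under inverses, and let $c\in M$ be the largest value of $\lambda$ on it. By (ii), every element of $M$ is at most $nc$ for some standard integer $n$. If $M$ were non-standard, it would have an element $b\geq c$ exceeding all standard integers, and then $b^2>nc$ for all standard $n$. Hence $M\cong\N$. Now (iii) has its intended meaning, and induction on length gives $E(n)=w_n(\bar t)$. Since $E$ is surjective, $\bar t$ generates $H$.
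\end{proof}

For an arithmetical sentence $\psi$, let $\psi^*(\bar x)$ be the conjunction of $\theta(\bar x)$ with the translation of $\psi$ in which $+$, $\times$ become $\oplus$, $\otimes$ and the extra predicate becomes $E(n)=1$. Proposition \ref{theta} gives at once

\begin{cor}\label{star}
If $W(G,\bar s)$ satisfies $\psi$, then $G\models\psi^*(\bar s)$. If $H$ is finitely generated and $H\models\psi^*(\bar t)$, then $\bar t$ generates $H$ and $W(H,\bar t)$ satisfies $\psi$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{B}]
(a) Let $H$ be finitely generated and elementarily equivalent to $G$. If $G$ has the arithmetical property expressed by $\psi$, then $H\models(\exists\bar x)\psi^*(\bar x)$. So $H$ is generated by $d$ elements and has this property. Since arithmetical properties are closed under negation, $G$ and $H$ have the same ones. The converse holds because satisfying a given first-order sentence is an arithmetical property, by Lemma \ref{easy}.

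(b) Suppose that $G$ is prime, and that $H$ is finitely generated and elementarily equivalent to $G$. There is an elementary embedding $G\to H$. The image of $\bar s$ satisfies $\theta$ and so generates $H$. Hence the embedding is an isomorphism.

Now suppose that the theory of $G$ has fewer than $2^{\aleph_0}$ finitely generated models up to isomorphism. We show that $G$ is prime. In the compact metrizable space of complete $d$-types of this theory, let $Z$ be the set of types that contain $\theta$ and are realized by a generating tuple of some model. By the Tarski--Vaught test, a type $p$ containing $\theta$ lies in $Z$ if and only if for every formula $\varphi(\bar x,y)$
$$\neg(\exists y)\varphi(\bar x,y)\in p\qquad\hbox{or}\qquad\varphi(\bar x,w_n(\bar x))\in p\hbox{ for some }n.$$
So $Z$ is a $G_\delta$ set and hence a Polish space. It contains the type of $\bar s$. Each finitely generated group realizes only countably many types, so $|Z|<2^{\aleph_0}$. Therefore $Z$ has an isolated point $p$.

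Choose a formula $\chi$ that implies $\theta$ and belongs to $p$ but to no other member of $Z$. The theory of $G$ is complete, so $\chi$ has a solution in $G$. Every solution in $G$ generates $G$, by Proposition \ref{theta}, and so has type $p$. Thus $G\models(\forall\bar x)(\chi\to\varphi)$ for all $\varphi\in p$. So $G$ has a generating tuple with isolated type, and $G$ is prime.

(c) If $W(G,\bar s)$ is the only set satisfying $\psi$, then by Corollary \ref{star} the sentence $(\exists\bar x)\psi^*(\bar x)$ characterizes $G$ among finitely generated groups. Conversely, suppose that a sentence $\tau$ does so. Then $G$ is prime by (b), so some formula $\chi$ isolates the type of $\bar s$. If $\bar t$ generates $H$ and $H\models\tau\;\&\;\chi(\bar t)$, then $H\cong G$ and $\bar t$ has the same type as $\bar s$. In particular $W(H,\bar t)=W(G,\bar s)$. By Lemma \ref{easy}, this set is an arithmetical singleton.
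\end{proof}

The following criterion is convenient for uncountable families.

\begin{cor}\label{criterion}
Suppose that some arithmetical sentence is satisfied by $W(G,\bar s)$, and by only finitely many of the sets $W(G,\bar t)$ with $\bar t$ a generating $d$-tuple of $G$. Then $G$ is prime and first-order rigid.
\end{cor}

\begin{proof}
By specifying in addition the value of the predicate at finitely many integers, we obtain a sentence $\psi$ satisfied by $W(G,\bar s)$ and by no other set $W(G,\bar t)$. By Corollary \ref{star}, the formula $\psi^*$ defines the orbit of $\bar s$ under the automorphisms of $G$. So the type of $\bar s$ is isolated, and Theorem \ref{B}(b) applies.
\end{proof}

\section{Applications}

A group of automorphisms of a spherically homogeneous rooted tree is {\em weakly branch} if it is transitive on each level and every vertex has non-trivial rigid stabilizer; see \cite{BGS}. Its action on the boundary of the tree is then topologically transitive and locally moving.

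\begin{proof}[Proof of Corollary \ref{branch}]
The first assertion is a case of Corollary \ref{recursive}.

Let $\Xi$ be the set of sequences in $\{0,1,2\}^{\N}$ in which each symbol occurs infinitely often. The periodic Grigorchuk groups are the branch groups $G_\omega$ with $\omega\in\Xi$. Let $W_\omega$ be the word problem of $G_\omega$ for its four standard generators, whose action on the binary tree is computable from $\omega$. We use two known facts.
\begin{enumerate}
\item[(1)] The map $\omega\mapsto W_\omega$ extends to a continuous map $\{0,1,2\}^{\N}\to2^{\N}$ whose values outside $\Xi$ are word problems of non-periodic groups \cite[Sections 2 and 6]{Gr}.
\item[(2)] If $\omega,\omega'\in\Xi$ and $G_\omega\cong G_{\omega'}$, then $\omega'$ is obtained from $\omega$ by a permutation of the three symbols \cite[Section 2.10]{Ne05}.
\end{enumerate}
List effectively the sequences $\omega_0,\omega_1,\dots$ that end in $012012\cdots$. The sets $W_{\omega_j}$ are uniformly arithmetical. So there is an arithmetical sentence $\psi$ saying of a set $A$ that for each $n$ there is $j$ such that $A$ and $W_{\omega_j}$ agree below $n$. The $\omega_j$ are dense in the compact space $\{0,1,2\}^{\N}$, so the sets satisfying $\psi$ are exactly the values of the map in (1). For $\omega\in\Xi$, at most six of these are word problems of $G_\omega$, by (1) and (2). Now apply Corollary \ref{criterion}.
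\end{proof}

In particular, the Gupta--Sidki $p$-groups and the Basilica group are QFA. However, not all branch groups are rigid.

\begin{example}
Nekrashevych \cite{Ne07} constructed $3$-generator branch groups $\mathcal D_v$, for $v\in\{0,1\}^{\N}$, such that $\mathcal D_v\cong\mathcal D_{v'}$ if and only if $v,v'$ differ in only finitely many places. The action of the generators on the tree is computable from $v$. Following Osin \cite{Os}, note that the set of $v$ for which $\mathcal D_v$ satisfies a given sentence is Borel and invariant under finite changes, and so is meagre or comeagre. Hence the groups $\mathcal D_v$ for $v$ in some comeagre set are all elementarily equivalent, and they fall under the second case of Theorem \ref{B}(b). For the dense set of recursive sequences $v$, on the other hand, the word problem is arithmetical and $\mathcal D_v$ is QFA by Corollary \ref{recursive}.
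\end{example}

We turn to simple groups. The Higman--Thompson groups and the Brin--Thompson groups $nV$ are finitely presented, and their defining actions are topologically transitive and locally moving. So Corollary \ref{recursive} applies to them all.

The derived group of the topological full group of an infinite minimal subshift also acts on the subshift as a topologically transitive locally moving group. It is finitely generated and simple \cite{Ma}, and amenable \cite{JM}. Its word problem is soluble if the language of the subshift is recursive \cite{GM}. So we have

\begin{cor}
The derived group of the topological full group of an infinite minimal subshift with recursive language is bi-interpretable with $\Z$, QFA and prime. In particular, there are infinite simple amenable QFA groups.
\end{cor}

The locally approximating groups of \cite{KN} are topologically transitive and locally moving. Theorems \ref{A} and \ref{B} therefore hold for all finitely generated ones, with no extra hypothesis in dimension one. Under conditions which imply that such a group $G$ is prime, it is shown in \cite{KN} that $G$ is an elementary retract of every finitely presented group $H$ elementarily equivalent to it. By Theorem \ref{B}(b) we have $H\cong G$, even if $H$ is only finitely generated.

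It remains to prove the embedding theorem.

\begin{proof}[Proof of Corollary \ref{embed}]
QFA groups have hyperarithmetical word problem, by a theorem of Morozov and Nies \cite{MN}. Hence so do their finitely generated subgroups.

Conversely, let $K$ be finitely generated with hyperarithmetical word problem. This word problem is recursive in an iterated jump $A$ of the empty set along a recursive ordinal, and every such $A$ is an arithmetical singleton \cite[Chapter II]{Sa}. Any set $B$ Turing equivalent to $A$ is also an arithmetical singleton. Indeed, if $A=\Psi^B$ and $B=\Phi^A$, then $B$ is the only set $Y$ such that $\Psi^Y$ is total, $\Psi^Y$ satisfies the sentence characterizing $A$, and $\Phi^{\Psi^Y}=Y$.

By the normal form theorem for amalgamated products, the word problem of
$$L=\langle a,b,c,f\mid b^{a^n}=f^{c^n}\ (n\in A)\rangle$$
is Turing equivalent to $A$. So is that of $Q=K\times L$. Let $G$ be the twisted Brin--Thompson group for the regular action of $Q$. By \cite{BZ}, the group $G$ is finitely generated and simple, and it contains $Q$.

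Recall that $G$ acts on the Cantor cube $(\{0,1\}^{\N})^Q$. A {\em brick} is a subset obtained by prescribing finite prefixes in finitely many coordinates. An element of $G$ is given by a bijection between two finite partitions into bricks, together with an element $q\in Q$ for each pair of corresponding bricks. It deletes the prefixes of the first brick, permutes the coordinates by $q$, and attaches the prefixes of the second. Any two disjoint bricks are interchanged by an element that fixes all other points, so $G$ is topologically transitive and locally moving.

Products and inverses of these finite descriptions can be computed from the word problem of $Q$. A description represents the identity exactly when corresponding bricks are equal and each $q$ is trivial. So the word problem of $G$ is Turing equivalent to $A$, and $G$ is QFA by Theorem \ref{B}(c).
\end{proof}

\end{document}
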